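\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sch}{\operatorname{Sch}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{lemmaA}{Lemma A}

\begin{document}
\title[Determination of space-time by nine observers]
{Determination of the conformal structure of space-time by nine observers without clocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
{\it Flashes of light are emitted at the points of an unknown, relatively
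compact region $V$ of a globally hyperbolic Lorentzian manifold of dimension
$n\geq 3$. Kurylev, Lassas and Uhlmann showed that observations of the flashes
in an open set determine the conformal structure of $V$. We prove that
$N=\max(2n+1,\frac12 n(n+1)-1)$ generic observers suffice, and that each of them
has to record only the order in which the flashes first arrive. No assumption is
made on conjugate points or cut points. The number $N$ is optimal in every
dimension. In particular, in a four-dimensional space-time nine generic
observers determine the conformal structure, while eight observers never do,
even if they record the exact times of the first arrivals.}

\tableofcontents

\section{Introduction and main results}

We study an inverse problem with passive observations on a globally hyperbolic
Lorentzian manifold. Point sources fill an unknown region $V$, and their light is
seen by observers who may be far away from $V$. Kurylev, Lassas and Uhlmann
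\cite[Thm.\ 1.2]{KLU13} proved that the topological, differentiable and conformal
structures of $V$ are determined when the observers fill an open set $U$. Their
data come from a continuum of observers and include the differentiable structure
of $U$.

We ask how many observers are actually needed and how little each of them can
record. We find the exact number, which depends only on the dimension, and we
show that the observers need neither clocks nor any knowledge of their
positions or of the directions from which the light comes.

\subsection{Notations}

Throughout, $(M,g)$ is a connected, time-oriented, globally hyperbolic
Lorentzian manifold of dimension $n\geq3$ and signature $(-,+,\dots,+)$. Smooth
means $C^\infty$. We write $p\ll q$ if a future-pointing time-like path leads
from $p$ to $q$, and $p\leq q$ if $p=q$ or a future-pointing causal path leads
from $p$ to $q$. The corresponding futures and pasts are $I^\pm(p)$ and
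$J^\pm(p)$. The cones of non-zero future- and past-pointing light-like vectors at
$q$ are $L_q^\pm M$. The dual metric is $g^{-1}$, and $v^\flat=g(v,\cdot)$.

An {\it observer} is a smooth future-pointing time-like path $\mu:[-1,1]\to M$.
For $q$ in the open set $D(\mu)=I^-(\mu(1))\setminus J^-(\mu(-1))$, light from
$q$ first reaches $\mu$ at the {\it arrival time}
\[
f_\mu(q)=\min\{s\in[-1,1];\ q\leq\mu(s)\}.
\]

\begin{definition}
A family of observers $(\mu_a)_{a\in A}$, where $A$ is a manifold, is
admissible if $(a,s)\mapsto\mu_a(s)$ is smooth and is a submersion on
$A\times(-1,1)$. A subset of $A^m$ is negligible if it is contained in a
countable union of compact sets of measure zero. A statement holds for generic
$(a_1,\dots,a_m)$ if it holds outside a negligible set.
\end{definition}

Thus the generic tuples have full measure and are also generic in the sense of
Baire. The basic example is the {\it family of freely falling observers} used in
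\cite{KLU13}. Here $A\subset TM$ is an open set of future-pointing time-like
vectors and $\mu_a$ is the geodesic with $\dot\mu_a(0)=a$. Another example is
formed by the parallel lines in tubular coordinates around any time-like path.
In both cases $A$ can be arbitrarily small, so all observers can stay as close
to one world line as we wish.

\subsection{Inverse problem for the arrival orders}

\begin{definition}
A setting $(M,g,(\mu_j)_{j=1}^m,V)$ consists of a manifold $(M,g)$ as above,
observers $\mu_j$, and a non-empty open set $V\subset\bigcap_jD(\mu_j)$. We write
$f_j=f_{\mu_j}$ and $F=(f_1,\dots,f_m)$, and use tildes for the objects of a
second setting. A bijection $\Psi:V\to\wt V$ preserves the arrival orders if
\begin{equation}\label{orders}
f_j(p)\leq f_j(q)\quad\Longleftrightarrow\quad
\wt f_j(\Psi(p))\leq\wt f_j(\Psi(q))
\end{equation}
for all $p,q\in V$ and $j=1,\dots,m$.
\end{definition}

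No continuity of $\Psi$ is assumed. The data are an abstract set of flashes and
$m$ orderings of that set. Let
\[
N(n)=\max\Big(2n+1,\ \frac{n(n+1)}2-1\Big).
\]
Then $N(3)=7$, $N(4)=9$, and $N(n)=\frac12n(n+1)-1$ for all $n\geq4$. Our main
result is the following.

\begin{theorem}\label{main}
Let $(\mu_a)_{a\in A}$ be an admissible family on $(M,g)$, let $W$ be an open
set contained in $D(\mu_a)$ for all $a\in A$, and let $N=N(n)$. For generic
$(a_1,\dots,a_N)\in A^N$ the observers $\mu_j=\mu_{a_j}$ have the following
property.

Let $V$ be a non-empty open set whose closure is a compact subset of $W$, and
let $(\wt M,\wt g,(\wt\mu_j)_{j=1}^N,\wt V)$ be any setting of dimension $n$.
Then every bijection $\Psi:V\to\wt V$ that preserves the arrival orders is a
smooth diffeomorphism, and $\Psi^*\wt g$ is conformal to $g$. Moreover, $\Psi$
preserves the time orientation and maps $V\cap\mu_j$ onto $\wt V\cap\wt\mu_j$.
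\end{theorem}

Both metrics are arbitrary, and so are the observers $\wt\mu_j$. Some condition
on the observers $\mu_j$ is necessary, since static observers on a common
hyperplane of the Minkowski space cannot distinguish a point from its mirror
image. The next theorem shows that $N(n)$ cannot be lowered, whatever the
manifold $(M,g)$ is, even if the arrival times themselves are recorded.

\begin{theorem}\label{sharp}
(i) Let $(M,g,(\mu_j)_{j=1}^m,V)$ be any setting with $m<\frac12n(n+1)-1$. There
is a globally hyperbolic metric $g'$ on $M$, equal to $g$ outside a compact
subset of $V\setminus\bigcup_j\mu_j$, such that $g$ and $g'$ give the same arrival
times $f_j$ on $V$, but $(V,g')$ is not conformally diffeomorphic to any open
subset of $(M,g)$. The metric $g'$ can be chosen arbitrarily close to $g$ in
$C^\infty$.

(ii) Let $(\mu_a)_{a\in A}$ be a family of freely falling observers, and let $W$
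be as in Theorem \ref{main}. Assume that $W$ meets one of the observers, and let
$m\leq2n$. Then for all $(a_1,\dots,a_m)$ in a non-empty open subset of $A^m$
there are non-homeomorphic open sets $V,\wt V$ with compact closures in $W$ and a
bijection $\Psi:V\to\wt V$ such that $F\circ\Psi=F$.
\end{theorem}

The first corollary treats unindexed data, as in \cite{KLU13}, and countably
many sources.

\begin{corollary}\label{unindexed}
Consider two settings of dimension $n$. Assume that in both of them the $N(n)$
observers and the source region are chosen like $\mu_j$ and $V$ in Theorem
\ref{main}.

(i) If $F(V)=\wt F(\wt V)$ as subsets of $\R^{N(n)}$, then $(V,g)$ and
$(\wt V,\wt g)$ are conformally diffeomorphic.

(ii) Let $V$ and $\wt V$ be connected and equal to the interiors of their
closures. Let $(q_i)$ and $(\wt q_i)$ be dense sequences in $V$ and $\wt V$ such
that, for all $i,k,j$, we have $f_j(q_i)\leq f_j(q_k)$ if and only if
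$\wt f_j(\wt q_i)\leq\wt f_j(\wt q_k)$. Then there is a conformal diffeomorphism
$\Psi:V\to\wt V$ with $\Psi(q_i)=\wt q_i$ for all $i$.
\end{corollary}

In Section \ref{sec:cor} we explain how part (i) implies
\cite[Thm.\ 1.2]{KLU13}. In vacuum, one clock is enough to find the conformal
factor as well. This should be compared with \cite[Cor.\ 1.3]{KLU13}, where the
metric is assumed to be known in an open set.

\begin{corollary}\label{vacuum}
In Theorem \ref{main}, assume that $V$ is connected, that $g|_V$ and
$\wt g|_{\wt V}$ are Ricci-flat, and that $\mu_1$ is a geodesic which meets $V$.
Assume also that the first observer measures proper time, in the sense that
$\mu_1$ and $\wt\mu_1$ have the same constant speed and $\wt f_1\circ\Psi=f_1$.
Then $\Psi$ is an isometry.
\end{corollary}

For product metrics we obtain a result in Riemannian geometry.

\begin{corollary}\label{riem}
Let $(X,h)$ be a closed connected Riemannian manifold of dimension $n-1\geq2$,
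and let $N=N(n)$. For generic $(z_1,\dots,z_N)\in X^N$ the following holds. If
$(\wt X,\wt h)$ is a closed connected Riemannian manifold of the same dimension,
$\wt z_1,\dots,\wt z_N\in\wt X$, and a bijection $\Psi_0:X\to\wt X$ satisfies
\[
d_h(x,z_j)-d_h(x,z_1)=d_{\wt h}(\Psi_0(x),\wt z_j)-d_{\wt h}(\Psi_0(x),\wt z_1)
\]
for all $x$ and $j$, then $\Psi_0$ is an isometry.
\end{corollary}

\noindent{\bf Example 1.} Suppose that nine space probes drift near the Earth and
watch supernovae in a distant region. As in \cite{KLU13}, we assume that a given
supernova can be recognized by all probes, for instance from its spectrum. Each
probe reports only the order in which it first sees the supernovae. In the
idealized limit where the supernovae are dense, the nine reports determine the
region and its light cones, however strong the gravitational lensing is. By
reversing time, the same theorems apply to nine satellites whose signals are
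received at the points of an unknown region.

\subsection{Earlier results and the ideas of the proof}

The closest earlier results are \cite[Thm.\ 1.2]{KLU13} and its refinement
\cite[Thm.\ 1.2]{KLU18}, which uses only the earliest observations in an open
set. Hintz and Uhlmann \cite{HU} treated observations on an open part of a
time-like boundary. Riemannian manifolds were determined from distance
differences to the points of an open set by Lassas and Saksala \cite{LS} and by
Ivanov \cite{Iv}; for approximate reconstruction from finitely many distances,
see \cite{FILLN}. For active measurements with a non-linear wave equation,
Nursultanov, Oksanen and Tzou \cite{NOT} showed that one world line of
observations is enough when the sources can be controlled. Theorem \ref{sharp}
shows that nothing of the kind holds for passive first arrivals. The present
paper concerns passive first arrivals only. We do not treat later images of a
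flash, stability, or the active problems of \cite{KLU13}.

Several ideas used below come from earlier work. Arrival times serve as
coordinates in \cite{KLU13} and, with time reversed, in relativistic positioning
\cite{Rov,CFM}. Finding a metric from eikonal equations is a standard device
\cite{KKL}. Oksanen, Rakesh and Salo \cite{ORS} use finitely many eikonal
equations in the Lorentzian Calder\'on problem, under the assumptions that for
one of the metrics the solutions are smooth, give global coordinates and satisfy
a spanning condition. The number $\frac12n(n+1)-1$ is the number of parameters
of a light cone, and it appears for this reason in \cite{Chu}, where a cone is
measured locally in given coordinates. The number $2n+1$ is that of Whitney's
embedding argument. Generic uniqueness of the source for static observers in the
known Minkowski metric was proved by Boutin and Kemper \cite{BK}.

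In our problem the manifold is unknown, the functions $f_j$ are singular on
unknown cut loci, and each $f_j$ is given only up to a monotone
reparametrization. The proof has three steps. First we show that generic
observers separate all points and provide a smooth chart at every point, in
spite of the cut loci. Then we prove that the reparametrizations are smooth. Here
we use the averaging method from the regularity theory of functional equations
\cite{Jar}; compare also the rigidity of webs \cite{DJ}. These two steps make
$\Psi$ conformal on an open dense set. Finally we cross the cut loci of the
second manifold, on which we have no assumptions. For this we combine the coarea
formula with a variant of Hawking's argument for the smoothness of causal maps
\cite{HKM}, see also \cite{Mal}.

\section{Proofs for the inverse problem for the arrival orders}

\subsection{Notations and definitions}

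We use the following standard facts on globally hyperbolic manifolds. For
(C1)--(C3) see \cite[Thm.\ 10.51 and Ch.\ 14]{ON}. Fact (C4) follows because no
inextendible causal path stays in a compact set, cf.\ \cite[Lem.\ 2.7]{KLU13}.
For (C5) see \cite{Chr,Min}.

\begin{itemize}
\item[(C1)] The relation $\leq$ is closed and $\ll$ is open. The set $I^\pm(q)$ is
the interior of $J^\pm(q)$ and is dense in it. If $p\leq q\ll r$ or
$p\ll q\leq r$, then $p\ll r$.
\item[(C2)] A causal path from $p$ to a point $q\notin I^+(p)$ is, up to
parametrization, an unbroken light-like geodesic, and none of its interior points
is conjugate to an end point.
\item[(C3)] Every point has arbitrarily small open neighborhoods $O$ such that
causal paths with end points in $O$ stay in $O$.
\item[(C4)] If $K,K'\subset M$ are compact, the vectors
$v\in L_q^+M\cup\{0\}$ with $q\in K$ and $\exp_qv\in K'$ form a compact set.
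\item[(C5)] If $c:[0,1]\to M$ is Lipschitz and $\dot c$ is almost everywhere
future-pointing causal or zero, then $c(0)\leq c(1)$.
\end{itemize}

Let $E(q)=J^+(q)\setminus I^+(q)$. If $x\in E(q)$ and $x\neq q$, then
$x=\exp_qv$ for some $v\in L_q^+M$ by (C2). We call the geodesic $\exp_q(tv)$,
$0\leq t\leq1$, a {\it ray} from $q$ to $x$. We denote the velocity of
$\exp_q(tv)$ at $t=1$ by $\wh v$. As there are no closed causal paths, two
different rays from $q$ to $x$ have non-parallel initial velocities and
non-parallel final velocities.

The pair $(q,x)$ is {\it regular} if there is exactly one ray from $q$ to $x$ and
$x$ is not conjugate to $q$ along it. By (C2),
\begin{equation}\label{interior}
\text{$(p,x)$ is regular if $p$ is an interior point of a ray ending at $x$.}
\end{equation}
The Gauss lemma states that $g(d\exp_q|_v\,w,\wh v)=g(w,v)$. Hence, for
$v\in L_q^+M$, the kernel of $d\exp_q|_v$ is tangent to $L_q^+M$. If this kernel
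is trivial, $d\exp_q|_v$ maps $T_v(L_q^+M)$ onto $\wh v^\perp$.

We call an open set $O$ {\it small} if it has the property in (C3) and is
contained in a geodesically convex open set. For distinct $q,x\in O$ we have
$x\in E(q)$ if and only if the geodesic from $q$ to $x$ in the convex set is
future-pointing and light-like \cite[Lem.\ 14.2]{ON}, and then $(q,x)$ is
regular.

For an observer $\mu$, let $R(\mu)$ be the set of those $q\in D(\mu)$ for which
$(q,\mu(f_\mu(q)))$ is regular. A ray from $q$ to $\mu$ means a ray from $q$ to
$\mu(f_\mu(q))$. Parts (i) and (ii) of the next lemma are essentially contained in
\cite[Sec.\ 2]{KLU13}.

\begin{lemma}\label{arrival}
Let $\mu$ be an observer and $f=f_\mu$.

(i) The function $f:D(\mu)\to(-1,1)$ is continuous and open, and its level sets
have no isolated points. If $p\leq q$ then $f(p)\leq f(q)$, and if $p\ll q$ then
$f(p)<f(q)$. The only point of $\mu$ in $E(q)$ is $\mu(f(q))$, and $f$ is
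constant on every ray from $q$ to $\mu$.

(ii) The set $R(\mu)$ is open and $f$ is smooth on it. If $q\in R(\mu)$ and $v$
is the initial velocity of the ray from $q$ to $\mu$, then
\begin{equation}\label{df}
df(q)=\ell_v:=\frac{v^\flat}{g(\wh v,\dot\mu(f(q)))}.
\end{equation}
In particular, $df(q)$ is light-like and is positive on future-pointing
time-like vectors.

(iii) The function $f$ is locally Lipschitz, and $D(\mu)\setminus R(\mu)$ has
measure zero.

(iv) Let $\nu$ be any observer, possibly $\nu=\mu$, and let $\Sigma$ be a level
set of $f$ in $D(\mu)\cap D(\nu)$. Then $R(\nu)\cap\Sigma$ is dense in $\Sigma$.
\end{lemma}

\begin{proof}
(i) By (C1), $f(q)\leq s$ is equivalent to $q\leq\mu(s)$, and $f(q)<s$ is
equivalent to $q\ll\mu(s)$. This gives continuity, the monotonicity claims and
the last sentence. Since $f$ increases strictly along time-like paths, it is
open. In coordinates $(t,y)$ centered at $q$ with $\p_t$ time-like, the
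intermediate value theorem shows that every $t$-line close to $q$ meets the level
set of $q$ at a point close to $q$.

(ii) Let $q_0\in R(\mu)$, and let $v_0$ be the initial velocity of its ray. Near
$v_0$, the map $TM\ni(q,v)\mapsto(q,\exp_qv)$ has a smooth inverse $v(q,x)$. Put
$\omega(q,x)=\frac12g(v(q,x),v(q,x))$. The first variation formula gives
$d_q\omega=-v^\flat$ and $d_x\omega=\wh v^\flat$. By (C4), the continuity of $f$
and the uniqueness of $v_0$, the initial velocities of all rays from $q$ to $\mu$
tend to $v_0$ as $q\to q_0$. Thus, for $q$ near $q_0$, the only such velocity is
$v(q,\mu(f(q)))$. Hence $q\in R(\mu)$ and $\omega(q,\mu(f(q)))=0$. Since
$g(\wh v,\dot\mu)<0$, the implicit function theorem gives the smoothness of $f$
and (\ref{df}).

(iii) Let $q\in D(\mu)\setminus\mu$, and let $\gamma$ be any ray from $q$ to $\mu$,
with initial velocity $v$. Let $c$ be a smooth path with $c(0)=q$ and
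$\dot c(0)=w$, and let $\lambda>\ell_v(w)$. Choose a variation $\gamma_\e$ of
$\gamma$ through paths from $c(\e)$ to $\mu(f(q)+\lambda\e)$ whose variation field
$Y(t)$ is affine in $t$ in a parallel frame. For all $t\in[0,1]$,
\[
\p_\e\,g(\dot\gamma_\e,\dot\gamma_\e)|_{\e=0}=2g(\nabla_tY,\dot\gamma)
=2\big(\lambda g(\dot\mu,\wh v)-g(w,v)\big)<0.
\]
So $\gamma_\e$ is time-like for small $\e>0$, and
$f(c(\e))\leq f(q)+\lambda\e$. Therefore
\begin{equation}\label{dini}
\limsup_{\e\to0+}\e^{-1}\big(f(c(\e))-f(q)\big)\leq\ell_v(w).
\end{equation}
Let $q$ vary in a compact subset of $D(\mu)$. By (C4), the parallel translations
along the rays and their inverses are bounded in an auxiliary Riemannian metric.
Thus $|v|\leq C|\wh v|\leq C'|g(\wh v,\dot\mu)|$, and $\ell_v$ is bounded. By
(\ref{dini}), in a coordinate ball $f$ is Lipschitz with a uniform constant on
all segments that avoid $\mu$. As $n\geq3$, every segment is a limit of such
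segments, and so $f$ is locally Lipschitz.

By Rademacher's theorem, $f$ is differentiable almost everywhere. At a point
$q\notin\mu$ of differentiability, (\ref{dini}) gives $df(q)=\ell_v$ for every
ray from $q$ to $\mu$, so the ray is unique. If its end points are conjugate,
then by the Gauss lemma $q$ is a critical value of the map
$(s,w)\mapsto\exp_{\mu(s)}w$, $w\in L^-_{\mu(s)}M$, whose domain has dimension
$n$. By Sard's theorem these points have measure zero.

(iv) Let $f=s$ on $\Sigma$. By (i), $\nu$ meets $\Sigma$ in at most one point, and
that point is not isolated in $\Sigma$. So it suffices to approximate a point
$q\in\Sigma\setminus\nu$. Take $q_k\to q$ with $q_k\ll q$, so that $f(q_k)<s$.
By (C4) we may assume that rays $\gamma_k$ from $q_k$ to $\nu$ converge to a ray
$\gamma$ from $q$ to $\nu$. By (\ref{interior}), the interior points of all these
rays are in $R(\nu)$. If $f(\gamma(t))=s$ for all small $t>0$, we are done.
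Otherwise, by monotonicity, $f(\gamma(t))>s$ for all small $t>0$. For each such
$t$ we have $f(\gamma_k(t))>s$ when $k$ is large, and then $\gamma_k((0,t))$ meets
$\Sigma$. This gives points of $R(\nu)\cap\Sigma$ arbitrarily close to $q$.
\end{proof}

The proofs of (i) and (ii) apply without change when $\mu=\mu_a$ depends smoothly
on a parameter. Thus the set of pairs $(a,q)$ with $q\in R(\mu_a)$ is open, and on
this set $f_{\mu_a}(q)$ and $v$ are smooth functions of $(a,q)$.

\subsection{Properties of generic observers}

In this subsection $(\mu_a)_{a\in A}$, $W$ and $N$ are as in Theorem \ref{main}.
A generic path misses a given set of codimension two. We need a version of this
fact for families of sets that may be singular.

Let $X$ be a manifold. For $T\subset X\times M$ we write
$T(\xi)=\{x;\ (\xi,x)\in T\}$. We say that $T$ is {\it thin over $X$} if it is
contained in a finite union of sets of the form $\{(\kappa(z),e(z));\ z\in C\}$.
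Here $Z$ is a manifold, $\kappa:Z\to X$ is a submersion, $e:Z\to M$ is smooth, and
$C\subset Z$ is a set on which the restriction of $de$ to $\ker d\kappa$ has rank
at most $n-2$. The pull-back of a thin set by a smooth map $X'\to X$ is thin, as
one sees by replacing $Z$ with the fiber product $X'\times_XZ$.

\begin{lemma}\label{thin}
Let $T$ be thin over $X$ and let $m>\dim X$. For generic $(a_1,\dots,a_m)$ there
is no $\xi\in X$ such that all the paths $\mu_{a_j}((-1,1))$ meet $T(\xi)$.
\end{lemma}

\begin{proof}
For each $j\leq m$ choose one of the finitely many pieces
$(Z_j,\kappa_j,e_j,C_j)$ that cover $T$. It is enough to treat each choice
separately. The fiber product
\[
Z=\{(z_1,\dots,z_m);\ \kappa_1(z_1)=\dots=\kappa_m(z_m)\}
\]
is a manifold, and $\bigoplus_j\ker d\kappa_j$ has codimension $\dim X$ in its
tangent space. Let $e=(e_1,\dots,e_m):Z\to M^m$. If $z_j\in C_j$ for all $j$, then
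\begin{equation}\label{rank}
\operatorname{rank}de(z)\leq\dim X+m(n-2)<m(n-1).
\end{equation}
The map $\pi(a,s)=(\mu_{a_j}(s_j))_{j=1}^m$ is a submersion from
$A^m\times(-1,1)^m$ to $M^m$. Hence $Z'=\{(z,a,s);\ e(z)=\pi(a,s)\}$ is a manifold.
If the projection $Z'\to A^m$ is a submersion at $(z,a,s)$, then the range of
$d\pi$, which has dimension $mn$, is contained in the sum of the ranges of $de$
and $d_s\pi$. Since $d_s\pi$ has rank $m$, this is impossible when (\ref{rank})
holds. So the exceptional tuples are critical values of $Z'\to A^m$. The set of
critical values is $\sigma$-compact, and by Sard's theorem it has measure zero.
\end{proof}

\begin{proposition}\label{generic}
For generic $(a_1,\dots,a_N)$ the observers $\mu_j=\mu_{a_j}$ have the following
properties.
\begin{itemize}
\item[(G1)] The paths $\mu_j((-1,1))$ are pairwise disjoint.
\item[(G2)] The map $F:W\to\R^N$ is injective.
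\item[(G3)] For every $q\in W$ and every $l$, the covectors $df_k(q)$ with
$k\neq l$ and $q\in R(\mu_k)$ span $T_q^*M$.
\item[(G4)] There is a dense set of points $q\in W$ such that
$q\in\bigcap_jR(\mu_j)$ and every quadratic form on $T_q^*M$ that vanishes at
$df_1(q),\dots,df_N(q)$ is a multiple of $g^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We start by constructing four thin sets. Let $L\subset L^+M$ be the open set
where $\exp$ is defined, and let $L^0\subset L$ be the open set of those
$v\in L_q$, $q\in M$, for which $d\exp_q|_v$ is invertible.

Let $T_1$ consist of the points $((q,q'),x)$ such that $x=\exp_qv=\exp_{q'}v'$
for some $v,v'\in L^0$ with $\wh v$ and $\wh v'$ not parallel. At such a pair
$(v,v')$ we have $\wh v^\perp+(\wh v')^\perp=T_xM$. Thus the map
$\exp\times\exp$ is transversal to the diagonal of $M\times M$ already on the
fiber $L_q^0\times L_{q'}^0$. It follows that these pairs form a manifold, on
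which $(v,v')\mapsto(q,q')$ is a submersion with fibers of dimension
$2(n-1)-n=n-2$. So $T_1$ is thin over $M\times M$.

Let $T_2$ consist of the non-regular pairs $(q,x)$ with $x\in E(q)$. For such a
pair, either $x=q$, or $x=\exp_qv$ with $v\in L\setminus L^0$, or
$x\in T_1(q,q)$. In the second case $\exp_q|_{L_q}$ has rank at most $n-2$ at $v$
by the Gauss lemma. So $T_2$ is thin over $M$.

For $w\in L_q^+M$, let $T_3(w)$ be the maximal geodesic $t\mapsto\exp_q(tw)$.
Since $1\leq n-2$, the set $T_3$ is thin over $L^+M$.

Let $SM=\{w\in TM;\ g(w,w)=1\}$. For $w\in S_qM$, let $T_4(w)$ be the set of the
points $\exp_qv$ with $v\in L_q$ and $g(v,w)=0$. As $w$ is not parallel to $v$,
the function $g(\cdot,w)$ has non-zero differential on $L_q$. So the pairs
$(w,v)$ form a manifold on which $(w,v)\mapsto w$ is a submersion with fibers of
dimension $n-2$, and $T_4$ is thin over $SM$. Both $L^+M$ and $SM$ have dimension
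$2n-1$.

\smallskip
(G1) The equation $\mu_a(s)=\mu_{a'}(s')$ defines a manifold of dimension
$2\dim A+2-n<2\dim A$. Its projection to $A^2$ is negligible.

\smallskip
(G2) Suppose that $q\neq q'$ and $F(q)=F(q')$. Then all the points
$x_j=\mu_j(f_j(q))$ belong to $E(q)\cap E(q')$. Since $N>2n$, Lemma \ref{thin}
shows that for generic observers some $x_j$ lies outside
$T_1(q,q')\cup T_2(q)\cup T_2(q')$. Then $(q,x_j)$ and $(q',x_j)$ are regular and
the two rays have parallel final velocities. After interchanging $q$ and $q'$ if
necessary, we have $q'=\exp_qw$ with $w\in L_q^+M$. For every $k$ we have
$q'\leq x_k$ and $x_k\notin I^+(q)$, so (C2) implies that $x_k\in T_3(w)$. This too
is excluded for generic observers by Lemma \ref{thin}.

\smallskip
(G3) Suppose that the covectors in (G3) annihilate a vector $w\neq0$. If there
is at least one such covector, $w$ is not time-like by (\ref{df}). If there is
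none, we can choose $w$ freely. Hence we may assume that $w\in L_q^+M$ or
$w\in S_qM$. Let $k\neq l$ and $x_k=\mu_k(f_k(q))$. By (\ref{df}), either
$x_k\in T_2(q)$, or $x_k=\exp_qv$ with $v\in L_q$ and $g(v,w)=0$. Orthogonal
light-like vectors are parallel. Therefore the $N-1$ observers $\mu_k$, $k\neq l$,
all meet $T_2(q)\cup T_3(w)$ if $w\in L_q^+M$, and they all meet
$T_2(q)\cup T_4(w)$ if $w\in S_qM$. Since $N-1>2n-1$, Lemma \ref{thin} excludes
both cases for generic observers.

\smallskip
(G4) It suffices to show that a fixed $q\in W$ has the stated property for
generic observers, and to apply this to a countable dense set. The set
$A_q=\{a;\ q\in R(\mu_a)\}$ is open. Its complement is negligible, by Lemma
\ref{thin} applied to $T_2(q)$ with $X$ a point and $m=1$. For $a\in A_q$, let
$v(a)$ be the initial velocity of the ray from $q$ to $\mu_a$. Near $v(a)$, the
map $\exp_q$ identifies $L_q^+M$ with a hypersurface transversal to $\mu_a$. The
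inverse image of this hypersurface under the submersion $(a,s)\mapsto\mu_a(s)$ is
locally the graph $s=f_{\mu_a}(q)$. Hence $v:A_q\to L_q^+M$ is a submersion.

A quadratic form that vanishes on the whole light cone is a multiple of the
metric. The space of quadratic forms has dimension $\frac12n(n+1)\leq N+1$.
Choosing the vectors one at a time, we thus find $v_1,\dots,v_N\in L_q^+M$ such
that only multiples of $g^{-1}$ vanish at all $v_j^\flat$. The tuples without this
property are the common zeros of certain minors. They form a proper analytic
subset of the connected manifold $(L_q^+M)^N$, and so a closed set of measure
zero. The inverse image of this set in $A_q^N$ is negligible. By (\ref{df}), this
proves (G4).
\end{proof}

\subsection{Determination of the topology and of the clocks}

From now until the end of the proof of Theorem \ref{main}, we assume that
(G1)--(G4) hold and that $\Psi:V\to\wt V$ satisfies (\ref{orders}). We put
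\[
\Theta=\Psi^{-1},\qquad \wt R=\wt V\cap\bigcap_{j=1}^NR(\wt\mu_j).
\]
By Lemma \ref{arrival}, $\wt R$ is open and has full measure in $\wt V$.

\begin{lemma}\label{homeo}
There are increasing homeomorphisms $\psi_j:\wt f_j(\wt V)\to f_j(V)$ such that
\begin{equation}\label{clock}
f_j\circ\Theta=\psi_j\circ\wt f_j,\qquad j=1,\dots,N.
\end{equation}
Moreover, $\Theta$ is a homeomorphism.
\end{lemma}

\begin{proof}
By (\ref{orders}), formula (\ref{clock}) defines strictly increasing bijections
$\psi_j$. Their domains and ranges are open in $\R$ by Lemma \ref{arrival} (i). The
topology of an open subset of $\R$ is its order topology, so each $\psi_j$ is a
homeomorphism. By (G2), $F$ is a homeomorphism of the compact set $\cl(V)$ onto
its image. Hence $\Theta=F^{-1}\circ(\psi_j\circ\wt f_j)_{j=1}^N$ is continuous. It
is open by the invariance of domain.
\end{proof}

\begin{lemma}\label{smoothclock}
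The functions $\psi_j$ are smooth.
\end{lemma}

\begin{proof}
{\it Step 1: A functional equation.} Fix $l$ and $s_0\in\wt f_l(\wt V)$. The
homeomorphism $\Theta$ maps the level set $\{\wt f_l=s_0\}\cap\wt V$ onto a level
set of $f_l$ in $V$. Applying Lemma \ref{arrival} (ii) and (iv) on both manifolds,
we see that
\[
\Sigma=\Big\{p\in\wt R;\ \wt f_l(p)=s_0,\ \Theta(p)\in\bigcap_jR(\mu_j)\Big\}
\]
is open and dense in the first level set. Thus $\Sigma$ and $\Theta(\Sigma)$ are
non-empty smooth hypersurfaces.

Let $k\neq l$. We claim that $\wt f_k$ is not constant on any non-empty open subset
of $\Sigma$. Otherwise $f_k$ and $f_l$ are both constant on a non-empty open subset
$\Sigma'$ of $\Theta(\Sigma)$. The points $x=\mu_l(f_l(q))$ and $x'=\mu_k(f_k(q))$
then do not depend on $q\in\Sigma'$, and $x\neq x'$ by (G1). Since $df_k$ and $df_l$
are parallel on $\Sigma'$, formula (\ref{df}) shows that $x$ and $x'$ lie on a common
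light-like geodesic. By symmetry we may assume that a future-pointing light-like
segment $\sigma$ runs from $x$ to $x'$. For every $q\in\Sigma'$ we have
$x'\notin I^+(q)$. So by (C2) the ray from $q$ to $x$, followed by $\sigma$, is
unbroken. Hence $\Sigma'$ is contained in the maximal extension of $\sigma$. This is
impossible, because $\dim\Sigma'=n-1\geq2$.

By the claim, the differential of $\wt f_k|_\Sigma$ is non-zero on an open dense
subset of $\Sigma$. We can therefore choose $p_0\in\Sigma$ and
$w\in T_{p_0}\Sigma$ such that $d\wt f_k(w)\neq0$ for all $k\neq l$. By (G3) there
is a set $\mathcal K$ of $n$ indices, with $l\notin\mathcal K$, such that
$(f_k)_{k\in\mathcal K}$ are smooth coordinates near $\Theta(p_0)$. Near this point
$f_l=H((f_k)_{k\in\mathcal K})$ with a smooth function $H$.

Choose a smooth map $p(s,y)\in\wt R$, defined near $(s_0,0)\in\R^2$, such that
$p(s_0,0)=p_0$, $\p_yp(s_0,0)=w$ and $\wt f_l(p(s,y))=s$. Put
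$h_k(s,y)=\wt f_k(p(s,y))$. By (\ref{clock}), on a neighborhood of the closure of a
small open rectangle $I\times Y$ around $(s_0,0)$ we have
\begin{equation}\label{FE}
\psi_l(s)=H\big((\psi_k(h_k(s,y)))_{k\in\mathcal K}\big),\qquad
\p_yh_k\neq0\quad\text{for }k\in\mathcal K.
\end{equation}

{\it Step 2: Lipschitz continuity.} Let $s,s'\in I$, with $\delta=|s-s'|$ small. As
the functions $\psi_k$ are increasing, (\ref{FE}) gives
\[
|\psi_l(s)-\psi_l(s')|\leq C\sum_{k\in\mathcal K}
\big(\psi_k(h_k(s,y)+C\delta)-\psi_k(h_k(s,y)-C\delta)\big).
\]
We integrate over $y\in Y$ and substitute $u=h_k(s,y)$ in the $k$th term. The
Jacobians are bounded. Since $|\psi_k|<1$, we have
\[
\int_\alpha^\beta\big(\psi_k(u+C\delta)-\psi_k(u-C\delta)\big)\,du\leq4C\delta .
\]
So $\psi_l$ is Lipschitz near $s_0$. As $l$ and $s_0$ were arbitrary, all $\psi_j$
are locally Lipschitz.

{\it Step 3: Higher regularity.} Assume that all $\psi_j$ are $C^r$ for some
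$r\geq0$. For each $s\in I$ and almost every $y\in Y$, every $\psi_k$,
$k\in\mathcal K$, is differentiable at $h_k(s,y)$. Hence (\ref{FE}) shows that
$\psi_l$ is differentiable at each $s\in I$, and that
\[
\psi_l'(s)=\sum_{k\in\mathcal K}b_k(s,y)\,\psi_k'(h_k(s,y))
\quad\text{for almost every }y.
\]
Here $b_k=(\p_kH)((\psi_i\circ h_i)_{i\in\mathcal K})\,\p_sh_k$ is $C^r$. We multiply
by a function $\chi\in C_0^\infty(Y)$ with integral one, integrate in $y$, and
again substitute $u=h_k(s,y)$. If $y_k(s,u)$ denotes the inverse function, we get
\[
\psi_l'(s)=\sum_{k\in\mathcal K}\int\psi_k'(u)B_k(s,u)\,du,\qquad
B_k(s,u)=\frac{\chi(y)\,b_k(s,y)}{|\p_yh_k(s,y)|}\bigg|_{y=y_k(s,u)}.
\]
Extended by zero, $B_k$ is $C^r$ on $I\times\R$. It vanishes for $u$ outside a
compact interval on which $\psi_k'$ is bounded. So $\psi_l'$ is $C^r$ on $I$. As $l$
and $s_0$ were arbitrary, all $\psi_j$ are $C^{r+1}$, and the lemma follows by
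induction.
\end{proof}

\subsection{Determination of the differentiable and conformal structures}

\begin{lemma}\label{ae}
The map $\Theta$ is locally Lipschitz on $\wt V$ and smooth on $\wt R$. There is an
open dense set $G\subset\wt R$ on which $\Theta$ is a conformal local diffeomorphism
that preserves the time orientation. On $\wt R\setminus G$ the rank of $d\Theta$ is
at most one.
\end{lemma}

\begin{proof}
By (G3), near any point of $V$ some $n$ of the functions $f_k$ are smooth
coordinates. In these coordinates the components of $\Theta$ are
$\psi_k\circ\wt f_k$. So the first claim follows from Lemmas \ref{arrival} and
\ref{smoothclock}.

For $p\in\wt R$ consider the quadratic form
$Q_p(\xi)=\wt g^{-1}(\xi\circ d\Theta_p,\xi\circ d\Theta_p)$ on $T^*_{\Theta(p)}M$.
Suppose that $\Theta(p)$ is in the dense set of (G4). By (\ref{clock}) we have
$df_j\circ d\Theta_p=\psi_j'\,d\wt f_j$, and so $Q_p(df_j)=0$ for all $j$. Thus
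\[
Q_p=\lambda(p)\,g^{-1}
\]
for some number $\lambda(p)$. By continuity this holds for all $p\in\wt R$, with a
continuous function $\lambda$. Let $G=\{\lambda\neq0\}$.

If $\lambda(p)=0$, the range of the transpose of $d\Theta_p$ is a subspace on which
$\wt g^{-1}$ vanishes, and so it has dimension at most one. Since $\Theta$ is open,
Sard's theorem shows that this cannot happen on a non-empty open set. Hence $G$ is
dense.

If $p\in G$, then $d\Theta_p$ is invertible, and $\lambda(p)>0$ because $g$ and $-g$
have different signatures when $n\geq3$. So $d\Theta_p$ is conformal. Let
$w\in T_p\wt M$ be future-pointing and time-like, and choose $k$ with
$\Theta(p)\in R(\mu_k)$. Then $df_k(d\Theta_pw)=\psi_k'\,d\wt f_k(w)\geq0$. Hence the
time-like vector $d\Theta_pw$ is future-pointing.
\end{proof}

The set $G$ may have infinitely many components, and we do not yet know that
$\Psi$ is Lipschitz. The next lemma carries causality across the complement of
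$G$ in both directions.

\begin{lemma}\label{causal}
(i) If a future-pointing time-like path in $\wt V$ leads from $p$ to $p'$, then
$\Theta(p)\leq\Theta(p')$.

(ii) If a future-pointing time-like path in $V$ leads from $q$ to $q'$, then
$\Psi(q)\leq\Psi(q')$.
\end{lemma}

\begin{proof}
By subdividing the path, we may assume that it is the segment $y=0$ in a compact
coordinate cylinder $Q=\{(t,y);\ 0\leq t\leq1,\ y\in B\}$. Here
$B\subset\R^{n-1}$ is a closed ball centered at zero, $\p_t$ is future-pointing and
time-like, and the image of $Q$ under $\Theta$ or $\Psi$ lies in one chart. As
$\leq$ is closed, it suffices to prove the claims for the segment
$[0,1]\times\{y\}$ for almost every $y\in B$.

(i) Since $G$ is dense, at every point of $\wt R$ the vector $d\Theta(\p_t)$ is
future-pointing causal or zero. By Fubini's theorem, for almost every $y$ we have
$(t,y)\in\wt R$ for almost every $t$. The claim follows by applying (C5) to the
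Lipschitz path $t\mapsto\Theta(t,y)$.

(ii) The map $y\circ\Theta$ is Lipschitz near $\Psi(Q)$, and its fibers in $\Psi(Q)$
are the simple arcs $\Gamma_y=\Psi([0,1]\times\{y\})$. Let $\mathcal J$ be its
$(n-1)$-dimensional Jacobian, and let $\mathcal H^1$ be the one-dimensional
Hausdorff measure in the chart. The coarea formula \cite[3.2.11]{Fed} states that
\[
\int_B\mathcal H^1(\Gamma_y\cap Z)\,dy=\int_Z\mathcal J\,dx
\]
for all Borel sets $Z\subset\Psi(Q)$. For $Z=\Psi(Q)$ the right-hand side is
finite. For $Z=\Psi(Q)\setminus G$ it vanishes. Indeed, $\wt V\setminus\wt R$ has
measure zero, and on $\wt R\setminus G$ we have
$\operatorname{rank}d\Theta\leq1<n-1$. So for almost every $y$,
\[
\mathcal H^1(\Gamma_y)<\infty,\qquad\mathcal H^1(\Gamma_y\setminus G)=0.
\]
The length of a simple arc equals its $\mathcal H^1$-measure \cite[2.10.13]{Fed}.
Thus we can parametrize $\Gamma_y$ by arc length, in the direction of increasing
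$t$, and obtain a Lipschitz path that lies in $G$ for almost all values of the
parameter. At these values its velocity is a positive multiple of $d\Psi(\p_t)$,
which is future-pointing and time-like by Lemma \ref{ae}. The claim follows from
(C5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be the set of the points of $V$ that have no neighborhood on which $\Psi$
is a smooth diffeomorphism onto its image. It is closed in $V$, and by Lemma
\ref{ae} it has empty interior. By the same lemma and continuity, $\Psi$ is
conformal and preserves the time orientation on $V\setminus S$. We show that $S$ is
empty.

Suppose that $q\in S$. Choose small neighborhoods $O\subset V$ of $q$ and
$\wt O\subset\wt V$ of $\Psi(q)$, and put $\Omega=O\cap\Theta(\wt O)$. Time-like
paths between points of $O$ stay in $O$, and the same holds for $\wt O$. So Lemma
\ref{causal} and (C1) give
\begin{equation}\label{iso}
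x\leq y\quad\Longleftrightarrow\quad\Psi(x)\leq\Psi(y),\qquad x,y\in\Omega.
\end{equation}
As $\Psi$ is a homeomorphism and $I^+$ is the interior of $J^+$, it follows that
for $x,y\in\Omega$ we have $y\in E(x)$ if and only if $\Psi(y)\in E(\Psi(x))$. We
claim that
\begin{equation}\label{propagate}
E(x)\cap\Omega\subset S\qquad\text{for all }x\in S\cap\Omega.
\end{equation}
Assume on the contrary that $y\in(E(x)\cap\Omega)\setminus S$. Since $n\geq3$, every
non-empty open subset of $L_x^+M$ spans $T_xM$. So there are points
$y_1,\dots,y_n\in(E(x)\cap\Omega)\setminus S$ near $y$ such that the rays from $x$ to
these points have linearly independent initial velocities. Choose observers
$\nu_i$ in $\Omega\setminus S$ with $\nu_i(0)=y_i$. Then $\wt\nu_i=\Psi\circ\nu_i$ are
observers in $\wt M$. Since $O$ and $\wt O$ are small, we have $x\in R(\nu_i)$ and
$\Psi(x)\in R(\wt\nu_i)$. By (\ref{df}), the functions $f_{\nu_i}$ are smooth
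coordinates near $x$. By (\ref{iso}), $f_{\nu_i}\circ\Theta=f_{\wt\nu_i}$ near
$\Psi(x)$, and these functions are smooth there. Hence $\Theta$ is smooth near
$\Psi(x)$. The same argument with the two manifolds interchanged shows that $\Psi$
is smooth near $x$. This contradicts $x\in S$ and proves (\ref{propagate}).

Let $\gamma:[0,1]\to\Omega$ be a ray starting from $q$. By (\ref{propagate}) it lies
in $S$. The open set
\[
Z=(\Omega\cap I^+(q))\setminus J^+(\gamma(1))
\]
is non-empty, as it contains all points of $I^+(q)$ that are close to $q$. For
$z\in Z$, let $t$ be the largest number with $\gamma(t)\leq z$. Then $t<1$, and since
$\ll$ is open we have $z\in E(\gamma(t))$. By (\ref{propagate}), $z\in S$. Thus
$Z\subset S$, although $S$ has empty interior. Hence $S=\emptyset$, and $\Psi$ is a
conformal diffeomorphism that preserves the time orientation.

It remains to consider the observers. A point $q\in V$ lies on $\mu_j$ if and only
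if $f_j$ is constant near $q$ on every future-pointing light-like geodesic ending
at $q$. Indeed, if $q\in\mu_j$, this follows from Lemma \ref{arrival} (i). If
$q\notin\mu_j$, take such a geodesic that is not tangent to a given ray from $q$ to
$\mu_j$. By (C2), $f_j<f_j(q)$ at its earlier points. The condition is preserved by
$\Psi$, and so $\Psi(V\cap\mu_j)=\wt V\cap\wt\mu_j$.
\end{proof}

\subsection{Proofs of the corollaries}\label{sec:cor}

In Corollary \ref{unindexed} the generic observers are understood to be those of
Proposition \ref{generic}, so $F$ and $\wt F$ are injective on $\cl(V)$ and
$\cl(\wt V)$.

\begin{proof}[Proof of Corollary \ref{unindexed}]
(i) Apply Theorem \ref{main} to $\Psi=\wt F^{-1}\circ F$.

(ii) The numbers $f_j(q_i)$ are dense in the open interval $f_j(V)$, whose closure
is $f_j(\cl(V))$. The same holds in the second setting. So the increasing map
$f_j(q_i)\mapsto\wt f_j(\wt q_i)$ extends to an increasing homeomorphism $\varphi_j$
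between the closed intervals. By density and compactness,
$\varphi=\varphi_1\times\dots\times\varphi_N$ maps $F(\cl(V))$ onto
$\wt F(\cl(\wt V))$. Then $\Psi=\wt F^{-1}\circ\varphi\circ F$ is a homeomorphism
from $\cl(V)$ onto $\cl(\wt V)$ with $\Psi(q_i)=\wt q_i$. By the invariance of domain
it maps $V$ onto $\wt V$. It satisfies (\ref{orders}), and Theorem \ref{main}
applies.
\end{proof}

Let us explain why (i) contains \cite[Thm.\ 1.2]{KLU13}. In that theorem, after a
change of parameter, $V$ and $\wt V$ are relatively compact in $D(\mu)$ and
$D(\wt\mu)$ for two observers $\mu$ and $\wt\mu$. A diffeomorphism
$\Phi:U\to\wt U$ between neighborhoods of these observers satisfies
$\Phi\circ\mu=\wt\mu$. It maps the collection of the intersections of $U$ with the
future light cones of the points of $V$ onto the corresponding collection for
$\wt V$. Embed $\mu$ in an admissible family $\mu_a$ in $U$. If $A$ is small enough,
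then $\Phi\circ\mu_a$ is also admissible, and $\cl(V)$ and $\cl(\wt V)$ have
neighborhoods that can serve as $W$ for the two families. Choose a tuple that is
generic for both. The first point of $\mu_a$ on the light cone of $q$ is
$\mu_a(f_{\mu_a}(q))$, and therefore $F(V)=\wt F(\wt V)$.

\begin{proof}[Proof of Corollary \ref{vacuum}]
Write $\Psi^*\wt g=\sigma^{-2}g$ with $\sigma>0$. Then
\[
\Ric(\sigma^{-2}g)-\Ric(g)=(n-2)\frac{\nabla d\sigma}\sigma+
\Big(\frac{\operatorname{tr}_g\nabla d\sigma}\sigma
-(n-1)\frac{g^{-1}(d\sigma,d\sigma)}{\sigma^2}\Big)g .
\]
The left-hand side vanishes. Hence $\nabla d\sigma=cg$ for some function $c$, and
$g^{-1}(d\sigma,d\sigma)=2c\sigma$. Differentiating the last identity gives $dc=0$.
By Theorem \ref{main} and the assumption $\wt f_1\circ\Psi=f_1$, we have
$\Psi(\mu_1(s))=\wt\mu_1(s)$ whenever $\mu_1(s)\in V$. Since the speeds agree,
$\sigma=1$ on a segment of the geodesic $\mu_1$. On this segment
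$cg(\dot\mu_1,\dot\mu_1)=(\sigma\circ\mu_1)''=0$, so $c=0$. Thus $d\sigma$ is
parallel, it is light-like or zero, and it annihilates the time-like vector
$\dot\mu_1$. Hence $d\sigma=0$ and $\sigma=1$ in $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{riem}]
Let $M=\R\times X$ and $g=-dt^2+h$. Put $T=2\operatorname{diam}X+2$. The observers
$\mu_z(s)=(Ts,z)$, $z\in X$, form an admissible family, and
$f_{\mu_z}(t,x)=(t+d_h(x,z))/T$. We take
\[
W=\{|t|<\operatorname{diam}X+2\},\qquad V=\{|t+d_h(x,z_1)|<1\},
\]
and define the second setting from $\wt X$ in the same way. Let
$\beta(x)=d_h(x,z_1)-d_{\wt h}(\Psi_0(x),\wt z_1)$. Then
$\Psi(t,x)=(t+\beta(x),\Psi_0(x))$ is a bijection $V\to\wt V$ that preserves the
arrival orders. By Theorem \ref{main}, $\beta$ and $\Psi_0$ are smooth, and
\[
-(dt+d\beta)^2+\Psi_0^*\wt h=c\,(-dt^2+h)
\]
for some function $c$. Comparing the components, we get $c=1$, $d\beta=0$ and
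$\Psi_0^*\wt h=h$.
\end{proof}

\section{Non-uniqueness for a smaller number of observers}

\subsection{Perturbations of the metric that are not observed}

\begin{proof}[Proof of Theorem \ref{sharp} (i)]
On the non-empty open set $V\cap\bigcap_jR(\mu_j)$, which does not meet the
observers, consider the linear equations
\[
h(df_j,df_j)=0,\qquad j=1,\dots,m,
\]
for a symmetric contravariant 2-tensor $h$. Choose a coordinate ball $B$ on which
this system has constant rank. Its solution spaces have dimension at least
$\frac12n(n+1)-m\geq2$. So there is a smooth solution $h$ on $B$ which is not a
multiple of $g^{-1}$ at the center of $B$. Fix closed balls $K$ and $K'$ with the
same center such that $K\subset\operatorname{int}K'\subset K'\subset B$. For small
$\chi\in C_0^\infty(B)$ supported in $K$, define
\[
g_\chi^{-1}=g^{-1}+\chi h .
\]
There is a globally hyperbolic metric for which all $g$-causal vectors are
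time-like \cite{Ger,BM}. If $\chi$ is small, all $g_\chi$-causal vectors are also
time-like for it, and so $g_\chi$ is globally hyperbolic. By Lemma A in the
appendix, there are arbitrarily small $\chi$ for which $(V,g_\chi)$ is not
conformally diffeomorphic to any open subset of $(M,g)$. It remains to show that
the arrival times do not change.

Write $\mu=\mu_j$, and let $\leq_\chi$ be the causal relation of $g_\chi$. We extend
$f=f_j$ to $M$ by $f(x)=\inf\{s;\ x\leq\mu(s)\}\in[-1,1]\cup\{\infty\}$. This
function is non-decreasing along future-pointing $g$-causal paths. In $B$ the
vector field $Y=-\operatorname{grad}_{g_\chi}f$ is light-like and future-pointing
for $g_\chi$, and $Yf=0$. Hence $f$ is non-decreasing along future-pointing
$g_\chi$-causal paths in $B$. Every path can be divided into pieces that lie in $B$
or in $M\setminus K$. Therefore
\begin{equation}\label{notearlier}
x\leq_\chi\mu(s)\quad\Longrightarrow\quad f(x)\leq f(\mu(s))=s.
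\end{equation}

Conversely, let $q\in V$ and $s=f(q)$. The set
\[
\mathcal A=\{q\}\cup\{x\in K';\ q\leq_\chi x,\ f(x)=s\}
\]
is compact. Let $x$ be a point of $\mathcal A$ where a time function of $g_\chi$
attains its maximum. Then $x\notin K$, since otherwise the flow of $Y$ would give a
later point of $\mathcal A$. If $x\neq\mu(s)$, consider a $g$-ray from $x$ to
$\mu(s)$. It does not meet $K$, since its first point in $K$ would be a later point
of $\mathcal A$. So this ray is also $g_\chi$-causal. In both cases
$q\leq_\chi x\leq_\chi\mu(s)$. Together with (\ref{notearlier}), this shows that the
arrival time of $q$ in the metric $g_\chi$ is $s$.
\end{proof}

\subsection{Sources that are not distinguished}

\begin{proof}[Proof of Theorem \ref{sharp} (ii)]
It suffices to treat $m=2n$. Let $x=\mu_{a_0}(s_0)\in W$. In a small neighborhood
of $x$ contained in $W$, choose $q$ and $q'$ that are joined to $x$ by rays with
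non-parallel final velocities. Near $x$, the set $Y=E(q)\cap E(q')$ is a manifold
of dimension $n-2$, and in each of the hypersurfaces $E(q)$ and $E(q')$ it is
transversal to the rays. For $y\in Y$ near $x$, let $v$ and $v'$ be the initial
velocities of the rays from $q$ and $q'$ to $y$. As $y$ varies, the directions of
$v$ and of $v'$ fill open sets of light-like directions. So the vectors $v$ span
$T_qM$, and the vectors $v'$ span $T_{q'}M$.

For every $u\in T_yM$ close to $\dot\mu_{a_0}(s_0)$ in $TM$ there is $a\in A$ with
$\mu_a(s_0)=y$ and $\dot\mu_a(s_0)=u$. The function
$(p,p')\mapsto f_{\mu_a}(p)-f_{\mu_a}(p')$ vanishes at $(q,q')$, and by (\ref{df})
its differential there is
\[
\Big(\frac{v^\flat}{g(\wh v,u)},\ -\frac{(v')^\flat}{g(\wh v',u)}\Big).
\]
The ratio $g(\wh v,u)/g(\wh v',u)$ is not constant in $u$. So the span of these
differentials contains $(v^\flat,0)$ and $(0,(v')^\flat)$ for all $y$ near $x$, and
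hence it is the whole cotangent space of $M\times M$. Choose $a_1,\dots,a_{2n}$ for
which the differentials form a basis. By the implicit function theorem, for every
nearby tuple there are distinct $p,p'\in W$ with $F(p)=F(p')$.

Let $B\ni p$ and $B'\ni p'$ be disjoint open coordinate balls with compact closures
in $W$, and let $z\in B\setminus\{p\}$. Put
\[
V=(B\setminus\{p,z\})\cup B',\qquad
\wt V=(B\setminus\{z\})\cup(B'\setminus\{p'\}).
\]
Let $\Psi:V\to\wt V$ send $p'$ to $p$ and fix all other points. It is a bijection
and $F\circ\Psi=F$. The set $V$ has a contractible component, and $\wt V$ has none.
\end{proof}

\section*{Appendix A: Perturbations that change the conformal type}

\begin{lemmaA}
Let $h$ be a smooth symmetric contravariant 2-tensor near $q\in M$ such that $h(q)$
is not a multiple of $g^{-1}(q)$. There are functions $\chi$, supported in a given
neighborhood of $q$ and arbitrarily small in $C^\infty$, with the following
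property. If $g_\chi^{-1}=g^{-1}+\chi h$, then no neighborhood of $q$ in
$(M,g_\chi)$ is conformally diffeomorphic to an open subset of $(M,g)$.
\end{lemmaA}

\begin{proof}
Let $\mathcal C(g)$ be the Weyl tensor of type $(1,3)$ if $n\geq4$, and the Cotton
tensor if $n=3$. It is conformally invariant and has order $r$ in the metric, where
$r=2$ or $r=3$, respectively. We use coordinates centered at $q$ and denote the
space of homogeneous polynomials of degree $k$ by $\mathcal P_k$. Fix $l\geq2$ with
$\dim\mathcal P_l>n^2+2n$. We take $\chi=\chi_0P$, where $\chi_0$ is a fixed cut-off
function equal to one near $q$ and $P\in\mathcal P_{l+r}$ is small. Let $j^l$ denote
the Taylor polynomial of degree $l$ at $q$. Then
\begin{equation}\label{jets}
j^lg_\chi=j^lg,\qquad j^l\mathcal C(g_\chi)=j^l\mathcal C(g)+c(\p)P .
\end{equation}
Here $c(\xi)$ is the symbol of the linearization of $\mathcal C$ at the constant
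metric $g(q)$, applied to $-h^\flat$, where $h^\flat$ is $h(q)$ with its indices
lowered. It is a tensor-valued homogeneous polynomial of degree $r$.

We first show that $c\neq0$. There is a light-like vector $z$ with
$h^\flat(z,z)\neq0$. Choose a covector $\xi$ with $g^{-1}(\xi,\xi)=1$ and $\xi(z)=0$.
Then $h^\flat$ is not a multiple of $g$ on $\ker\xi$. Hence
\[
h^\flat=h_0+\xi\otimes\eta+\eta\otimes\xi+\alpha g,
\]
where $h_0\neq0$ is trace-free and annihilates the vector $\xi^\sharp$ dual to $\xi$.
The other terms correspond to infinitesimal diffeomorphisms and conformal changes
of a flat metric, so the symbol vanishes on them. Up to non-zero constants and
lowering an index, the symbol applied to $h_0$ is the Kulkarni--Nomizu product of
$h_0$ and $\xi\otimes\xi-g/(n-2)$ if $n\geq4$, and it is
$\xi_k(h_0)_{ij}-\xi_j(h_0)_{ik}$ if $n=3$. Contracting with $\xi^\sharp$, twice in
the first case and once in the second, gives $\frac{n-3}{n-2}h_0$ and $h_0$. Thus
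$c(\xi)\neq0$.

A non-zero component of $c(\p)$ maps $\mathcal P_{l+r}$ onto $\mathcal P_l$. Indeed,
its adjoint for the inner products $\langle P,Q\rangle=P(\p)Q$ is multiplication by a
non-zero polynomial, which is injective. So by (\ref{jets}), as $P$ varies in any
open neighborhood of zero, $j^l\mathcal C(g_\chi)$ fills an open subset of an affine
space of dimension greater than $n^2+2n$.

Suppose now that $\phi^*g=e^{2u}g_\chi$ near $q$ for a local diffeomorphism $\phi$.
The transformation laws of the Christoffel symbols and of the Schouten tensor are
\begin{align*}
\p_i\p_j\phi^a&=\big(\Gamma^k_{ij}(g_\chi)+\delta_i^k\p_ju+\delta_j^k\p_iu
-(g_\chi)_{ij}\,g_\chi^{km}\p_mu\big)\p_k\phi^a\\
&\qquad-(\Gamma^a_{bc}(g)\circ\phi)\,\p_i\phi^b\,\p_j\phi^c,\\
\nabla^{g_\chi}du&=\Sch(g_\chi)-\phi^*\Sch(g)+du\otimes du
-\tfrac12g_\chi^{-1}(du,du)\,g_\chi .
\end{align*}
They express the second derivatives of $\phi$ and $u$ in terms of $\phi$, $d\phi$
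and $du$. By differentiating them repeatedly, we see that $j^{l+1}\phi$ is a smooth
function of $j^lg_\chi$ and of the $n^2+2n$ numbers $(\phi(q),d\phi(q),du(q))$. By
(\ref{jets}), $j^lg_\chi$ does not depend on $P$. Hence
$j^l\mathcal C(g_\chi)=j^l(\phi^*\mathcal C(g))$ lies in the image of one of countably
many smooth maps, one for each chart in a countable atlas of $M$. These maps do not
depend on $P$ and are defined on open subsets of $\R^{n^2+2n}$. The union of their
images has Hausdorff dimension at most $n^2+2n$, so it does not contain the open
subset of the affine space found above. Thus there are arbitrarily small $P$ for
which no such $\phi$ exists.
\end{proof}

\end{document}
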